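\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{algo}[theorem]{Algorithm}

\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
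\newcommand{\Mon}{\mathsf{Mon}}
\newcommand{\LM}{\mathsf{LM}}
\newcommand{\dom}{\mathsf{dom}}
\newcommand{\reg}{\mathsf{reg}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\gdiv}{\sqsubseteq_{\G}}

\title{A Dichotomy for the Computability of\\ Equivariant Gr\"obner Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\K$ be a computable field, and let a group act effectively oligomorphically on a set $\X$ of indeterminates. Ghosh and Lopez compute Gr\"obner bases of equivariant ideals of $\K[\X]$ when the group preserves a total order and the monomials with exponents in any well-quasi-order are well-quasi-ordered. We replace both hypotheses by the equivariant Hilbert basis property, and give one algorithm that works for all actions with this property. The hypothesis cannot be weakened further: for every effectively oligomorphic action without it, equivariant ideal membership is undecidable, already for binomial ideals. This proves the dichotomy conjecture of Ghosh and Lopez.
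\end{abstract}

\section{Introduction}

For a field $\K$ and a finite set $\X$ of indeterminates, two classical results make it possible to compute with the ideals of $\K[\X]$. Hilbert's basis theorem provides a finite generating set for each ideal. Buchberger's algorithm turns this set into a Gr\"obner basis, with which one decides membership \cite{CLO15}.

When $\X$ is infinite, finite generation fails. In algebraic statistics and in the study of systems that manipulate data, however, the indeterminates come with a group $\G$ of symmetries, and the relevant ideals are \emph{equivariant}, that is, invariant under $\G$. One then asks for generating sets made of finitely many orbits. The action has the \emph{equivariant Hilbert basis property} if every equivariant ideal has such a generating set. The \emph{equivariant ideal membership problem} asks whether a given polynomial lies in the ideal generated by finitely many given orbits.

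Ghosh and Lopez \cite[Concluding Remarks]{GLo25} conjectured that, for an effectively oligomorphic action, this problem is decidable exactly when the equivariant Hilbert basis property holds. The present paper proves their conjecture.

\subsection{Related Research}

For the symmetric group and for increasing maps of $\N$, the existence and computation of finite bases go back to Cohen \cite{Coh67,Coh87} and were developed in \cite{AH07,HS12,HKL18}. Ghosh and Lasota \cite{GLa24} proved that the equivariant Hilbert basis property makes divisibility up to $\G$ a well-quasi-order (WQO) on monomials, and that the converse holds when $\G$ preserves a total order. The closest result to ours is the following; the notation is recalled in Section~\ref{sec:prelim}.

\begin{theorem}[{Ghosh and Lopez \cite[Theorem 2]{GLo25}}]\label{thm:source}
Let $\G$ act effectively oligomorphically on $\X$ and preserve a computable total order. If $(\Mon_Y(\X),\gdiv)$ is a WQO for every WQO $Y$, then equivariant Gr\"obner bases are computable.
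\end{theorem}

They extend this to effective reducts of such actions, for which a suitable ordered expansion has to be supplied. In the other direction, they obtain undecidability when the edges of an infinite path in $\X$ are singled out by an orbit of pairs. For homogeneous $3$-graphs, they close the gap between paths and WQOs using a theorem of Lasota and Pi\'orkowski \cite{LP18}.

In general, that gap involves conjectures of Pouzet on labelled well-quasi-orders and on their ordered expansions \cite{Pou72,GLa24}. For hereditary classes of graphs, Duron, M\"ahlmann and Toru\'nczyk \cite{DMT26}, together with Dumas and Lopez \cite{DL26}, showed that two labels are as good as arbitrary ones. The proof in \cite{DMT26} passes through the model-theoretic notion of monadic NIP, which Braunfeld and Laskowski had proposed as the dividing line for well-quasi-ordering in $\omega$-categorical structures \cite[Conjecture 1]{BL21}. We use the same dividing line. The structure of its stable case was determined by Lachlan \cite{Lac92}.

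\subsection{Contributions}

Without an invariant order there is no canonical leading monomial, so we let the order depend on the indeterminates under consideration. Call an orbit-finite subset $\cB$ of an equivariant ideal $\cI$ a \emph{local Gr\"obner basis} if every finite $V\subseteq\X$ has a total order for which $\cB\cap\K[V]$ is a Gr\"obner basis of $\cI\cap\K[V]$. When these orders are the restrictions of one invariant order, $\cB$ is an equivariant Gr\"obner basis in the sense of \cite{GLo25}. In the statements below, $\K$ is a computable field.

\begin{theorem}[Computability]\label{thm:compute}
There is an algorithm which, given an effectively oligomorphic action with the equivariant Hilbert basis property and an orbit-finite set $H\subseteq\K[\X]$, computes a local Gr\"obner basis of the ideal generated by $H$. If the action preserves a computable total order, one can compute an equivariant Gr\"obner basis for that order.
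\end{theorem}

The algorithm accesses the action only through the two procedures in the definition of effective oligomorphism. It searches for a way of ordering finite sets, and verifies each candidate by a finite test. Our second result shows that its hypothesis is optimal.

\begin{theorem}[Undecidability]\label{thm:undec}
If an effectively oligomorphic action does not have the equivariant Hilbert basis property, then its equivariant ideal membership problem is undecidable, even when all the input polynomials are differences of two monomials.
\end{theorem}

Both are proved together with the following equivalence. The conjecture of Ghosh and Lopez is (2)$\Leftrightarrow$(4).

\begin{theorem}[Dichotomy]\label{thm:dichotomy}
For an effectively oligomorphic action of $\G$ on $\X$, the following are equivalent.
\begin{enumerate}
\item[(1)] Local Gr\"obner bases can be computed from orbit-finite sets of generators.
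\item[(2)] The equivariant ideal membership problem is decidable.
\item[(3)] The monomial reachability problem is decidable.
\item[(4)] The equivariant Hilbert basis property holds.
\item[(5)] $(\Mon(\X),\gdiv)$ is a WQO.
\item[(6)] $(\Mon_Y(\X),\gdiv)$ is a WQO for every WQO $Y$.
\item[(7)] The action is monadically NIP.
\end{enumerate}
\end{theorem}

Our subject is the algorithmic conditions (1)--(3). The implications among (4)--(7) serve as tools. We prove them in full, starting from the characterisations of monadic NIP in \cite{BL21}. We do not assume that $\G$ comes from a structure with a finite signature.

\paragraph{Organisation.} Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:algo} presents the algorithm, assuming that finite sets can be ordered in a suitable way. Sections~\ref{sec:cells} and~\ref{sec:orders} construct such orders for monadically NIP actions. Section~\ref{sec:undec} proves undecidability for all the other actions. The main theorems are assembled in Section~\ref{sec:dichotomy}.

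\section{Preliminaries}\label{sec:prelim}

\paragraph{Group actions.} The set $\X$ is countably infinite. All our statements depend only on the orbits of $\G$ on tuples. We may therefore assume that $\G$ is a \emph{closed} group of permutations: a permutation that agrees on every finite set with some element of $\G$ belongs to $\G$. We write $\G_A$ for the pointwise stabiliser of $A$. A set is \emph{orbit-finite} if it is a finite union of orbits; it is given to algorithms by representatives. We often identify a tuple with the set of its entries.

The action is \emph{oligomorphic} if every $\X^n$ is orbit-finite. It is \emph{effectively oligomorphic} if moreover one can decide whether two tuples are in the same orbit, and compute from $n$ representatives of the orbits of $\X^n$.

\paragraph{Well-quasi-orders and monomials.} A quasi-order is a WQO if every infinite sequence has indices $i<j$ with $y_i\le y_j$. A sequence with no such pair is \emph{bad}. WQOs are closed under finite disjoint unions, finite products, and finite words \cite{Hig52}.

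For a quasi-order $Y$, let $\Mon_Y(\X)$ be the set of finite subsets of $\X$ labelled by $Y$. We write $\mm\gdiv\mm'$ if some $g\in\G$ maps $\mm$ into $\mm'$ without decreasing any label. For $Y=\{1<2<\cdots\}$ this is the set $\Mon(\X)$ of monomials under divisibility up to $\G$.

We also need an ordered version. Let $\cH\le\G$. A labelled injective tuple $\bar a$ \emph{$\cH$-embeds} in $\bar b$ if some $g\in\cH$ maps $\bar a$ to a subsequence of $\bar b$ without decreasing any label. A family of injective tuples is \emph{$\cH$-good} if, for every WQO $Y$, its $Y$-labelled members form a WQO under $\cH$-embedding. A family of finite sets is \emph{$\cH$-orderable} if one can choose an enumeration of each member so that the chosen enumerations form an $\cH$-good family.

\paragraph{Gr\"obner bases and monomial rewriting.} Let $\dom(p)$ be the set of indeterminates of a polynomial $p$. An injective tuple $\bar a$ is a total order on its entries. We compare two monomials of $\K[\bar a]$ at the last entry where their exponents differ, and write $\LM(p)$ for the leading monomial. This is the order called reverse lexicographic in \cite{GLo25}. If $\LM(p)$ uses only a prefix of $\bar a$, then so does $p$.

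For an orbit-finite set $\cB$ of polynomials and a finite set $V$, put $\cB[V]=\cB\cap\K[V]$. This set is finite, and is computable when the action is effectively oligomorphic. If $\cB$ is a local Gr\"obner basis of $\cI$, then $p\in\cI$ if and only if $p$ lies in the ideal generated by $\cB[\dom(p)]$, which is decidable.

A \emph{monomial rewrite system} is an orbit-finite set of rules $\mm\leftrightarrow\mm'$. A rule replaces a factor $\mm$ of a monomial by $\mm'$, or conversely. The \emph{monomial reachability problem} asks whether a given system connects two given monomials. They are connected if and only if their difference lies in the ideal generated by the polynomials $\mm-\mm'$ \cite{MM82,GLa24}. Indeed, the linear form that sums the coefficients over one connected class vanishes on that ideal.

\paragraph{Definable sets and monadic NIP.} A closed oligomorphic group $\G$ is the automorphism group of the $\omega$-categorical structure on $\X$ whose relations are the orbits on tuples. Let $\Omega$ be a sufficiently saturated and homogeneous elementary extension. For finite $A\subseteq\X$, the $A$-definable relations are the $\G_A$-invariant ones, and there are finitely many of each arity. We use the same name for a definable set in $\X$ and in $\Omega$. \emph{Definable} means $A$-definable for some finite $A$, and \emph{$k$-definable} means that one can take $|A|\le k$. We write $\bar a\equiv_A\bar b$ for equality of types over $A$.

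The \emph{strong types} of $n$-tuples over a finite set $A$ are the classes of the finest $A$-definable equivalence relation on $\X^n$ with finitely many classes. Let $\G_A^\circ$ be the subgroup of $\G_A$ that preserves each strong type. By back-and-forth its orbits are the strong types, so it is oligomorphic. Increasing tuples of equal length from an infinite $A$-indiscernible sequence have the same strong type.

The action is \emph{monadically NIP} if every expansion by unary predicates of every model of this theory is NIP. We refer to \cite{Sim15} for NIP theories, and use the notion through the next result.

\begin{theorem}[{Braunfeld and Laskowski \cite[Theorem 1.1, as corrected]{BL21}; see also \cite[Section 2.1]{BL24}}]\label{thm:BL}
A monadically NIP theory has the following two properties.
\begin{itemize}
\item[\rm(DP)] If two sequences are mutually indiscernible and $x$ is a single element, then one of them is indiscernible over $x$.
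\item[\rm(IT)] If a sequence of tuples, indexed by an order without endpoints, is indiscernible over each element of a set $B$, then it is indiscernible over $B$.
\end{itemize}
If a complete theory is not monadically NIP, then there are a formula $\varphi$, tuples $\bar a_i,\bar b_j$ and single elements $c_{ij}$, for $i,j\in\Q$, such that $\varphi(\bar a_i,\bar b_j,c_{i'j'})$ holds exactly when $(i,j)=(i',j')$.
\end{theorem}

\section{Gr\"obner Bases Without an Invariant Order}\label{sec:algo}

In this section we replace the invariant order of Theorem~\ref{thm:source} by an invariant family of orders.

\begin{definition}
An \emph{order system} is an equivariant set $\cL$ of injective tuples that contains the empty tuple, is closed under subsequences, and has the \emph{insertion property}: for $\bar a\in\cL$ and $x\notin\bar a$, inserting $x$ at some place of $\bar a$ gives a member of $\cL$. It is \emph{good} if it is $\G$-good.
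\end{definition}

\begin{example}
If $\G$ preserves a total order, the increasing tuples form an order system. It is good exactly when $\Mon_Y(\X)$ is a WQO for every WQO $Y$. The automorphism group of the dense cyclic order preserves no total order, but the cyclically increasing tuples form an order system, which is good by Higman's lemma.
\end{example}

\begin{lemma}\label{lem:system}
If the family of all finite subsets of $\X$ is $\G$-orderable, there is a good order system.
\end{lemma}
\begin{proof}
Let $\cL_0$ be the closure of the chosen enumerations under $\G$ and under subsequences. It is $\G$-good, because omitted entries can be marked with a new incomparable label. Let $\cL$ consist of the tuples $\bar a$ such that every finite $V\supseteq\bar a$ has an enumeration in $\cL_0$ with subsequence $\bar a$. Then $\cL\subseteq\cL_0$ is equivariant, contains the empty tuple, and is closed under subsequences.

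Let $\bar a\in\cL$ and $x\notin\bar a$. Suppose that each insertion of $x$ lies outside $\cL$, the $i$-th because of a set $V_i$. Some enumeration of $\bigcup_iV_i$ in $\cL_0$ has subsequence $\bar a$. It induces one of the insertions, say the $i$-th, and its restriction to $V_i$ contradicts the choice of $V_i$.
\end{proof}

The argument of \cite{GLa24} for the existence of bases carries over to order systems.

\begin{lemma}\label{lem:hilbert}
If there is a good order system $\cL$, then the equivariant Hilbert basis property holds, and $\Mon_Y(\X)$ is a WQO for every WQO $Y$.
\end{lemma}
\begin{proof}
The second claim holds because every finite set has an enumeration in $\cL$. Let $\cI$ be an equivariant ideal. For each $\bar a\in\cL$ and each non-zero $p\in\cI\cap\K[\bar a]$, label $\bar a$ by the exponents of $\LM(p)$. There are finitely many of these labelled tuples such that each of the others embeds one of them. The orbits of the corresponding polynomials form a local Gr\"obner basis of $\cI$, and hence generate $\cI$.
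\end{proof}

For the rest of the section the action is effectively oligomorphic. For $V\subseteq\bar a$, let $\bar a^V$ list first the entries in $V$ and then the others, both in the order of $\bar a$. These reorderings play the role of the two copies of $\X$ in \cite{GLo25}.

\begin{algo}[$\mathsf{saturate}(\cL,H)$]\label{alg:saturate}
The input is a decidable order system $\cL$ and an orbit-finite set $H$ of polynomials. Start with $\cB=H\setminus\{0\}$ and repeat the following steps.
\begin{enumerate}
\item Let $w$ be the maximum of $|\dom(p)|$ for $p\in\cB$, or $0$ if $\cB$ is empty. Search, up to $\G$, for $\bar a\in\cL$ of length at most $2w$ and $V\subseteq\bar a$ such that $\cB[\bar a]$ is not a Gr\"obner basis, for the order $\bar a^V$, of the ideal it generates in $\K[\bar a]$. If there are none, return $\cB$.
\item Compute a non-zero $r$ in that ideal whose leading monomial is divisible by no leading monomial of $\cB[\bar a]$. Add the orbit of $r$ to $\cB$.
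\end{enumerate}
\end{algo}

Each round consists of finitely many classical Gr\"obner basis computations.

\begin{lemma}\label{lem:saturate}
Let $\cI$ be the ideal generated by $H$. If Algorithm~\ref{alg:saturate} returns $\cB$, then $\cB[\bar v]$ is a Gr\"obner basis of $\cI\cap\K[\bar v]$ for the order $\bar v$, for every $\bar v\in\cL$. If $\cL$ is good, the algorithm terminates.
\end{lemma}
\begin{proof}
At all times $\cB$ generates $\cI$. Suppose that it is returned. Take $\bar a\in\cL$ of any length, $V\subseteq\bar a$, and $p,q\in\cB[\bar a]$. The subsequence of $\bar a$ on $\dom(p)\cup\dom(q)$ has passed the test of step~1. So the S-polynomial of $p$ and $q$, for the order $\bar a^V$, reduces to zero. By Buchberger's criterion, $\cB[\bar a]$ is a Gr\"obner basis for $\bar a^V$ of the ideal it generates.

Now let $\bar v\in\cL$ enumerate $V$, and let $0\ne p\in\cI\cap\K[V]$. By the insertion property, $\bar v$ is a subsequence of some $\bar a\in\cL$ such that $p$ is in the ideal generated by $\cB[\bar a]$. Some $q\in\cB[\bar a]$ then satisfies $\LM(q)\mid\LM(p)$ for the order $\bar a^V$. Since $\bar v$ is a prefix of $\bar a^V$, we have $q\in\K[V]$, as required.

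For termination, record in each round the tuple $\bar a$. Label each entry by its exponent in $\LM(r)$, and by one of two incomparable marks that tells whether it is in $V$. Suppose that $g$ embeds the record of $r$ in the record of a later polynomial $r'$. Then $gr$ belonged to $\cB[\bar a']$ in that later round, and $\LM(gr)=g\,\LM(r)$ divides $\LM(r')$. This contradicts the choice of $r'$. Hence the records form a bad sequence, which is finite if $\cL$ is good.
\end{proof}

It remains to find a good order system. For a finite set $\cF$ of orbits of non-empty injective tuples, let $\cL_\cF$ be the decidable set of injective tuples that have no subsequence in an orbit of $\cF$. Let $f\ge1$ bound the lengths of the tuples in $\cF$. We need a finite test for the insertion property.

An \emph{obstruction} is a triple $(\bar b,x,y)$ with $\bar b\in\cL_\cF$, $x\notin\bar b$ and $y\in\bar b\cup\{\infty\}$, such that no insertion of $x$ to the left of $y$ is in $\cL_\cF$. Here $\infty$ stands after the last entry. The obstruction is \emph{$N$-witnessed} if $(\bar b',x,y)$ is an obstruction for some subsequence $\bar b'$ of $\bar b$ of length at most $N$. We call $(\cF,N)$ a \emph{certificate} if
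\begin{enumerate}
\item[(i)] every obstruction with $|\bar b|\le N+f$ is $N$-witnessed, and
\item[(ii)] no obstruction with $|\bar b|\le N$ has $y=\infty$.
\end{enumerate}
These conditions concern finitely many orbits, so they are decidable.

\begin{lemma}\label{lem:certificate}
If $(\cF,N)$ is a certificate, then $\cL_\cF$ is an order system. Every good order system equals $\cL_\cF$ for some certificate $(\cF,N)$.
\end{lemma}
\begin{proof}
Let $(\cF,N)$ be a certificate. We show that every obstruction $(\bar b,x,y)$ is $N$-witnessed, by induction on the number of entries to the left of $y$. By (ii), this gives the insertion property.

Inserting $x$ immediately before $y$ creates a forbidden subsequence. It consists of $x$ and a set $C$ of fewer than $f$ entries of $\bar b$. If $y$ has a predecessor $y^-$, let $\bar b'$ witness the obstruction $(\bar b,x,y^-)$; otherwise let $\bar b'$ be empty. Restrict $\bar b$ to $\bar b'\cup C\cup\{y\}$. In this restriction, an insertion to the left of $y^-$ is blocked by $\bar b'$, and the insertion immediately before $y$ is blocked by $C$. We have an obstruction of length at most $N+f$, and (i) applies.

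Let now $\cL$ be a good order system. We argue as for Pouzet's theorem on bounds \cite{Pou72}. Consider the pairs $(\bar b,x)$ with $\bar b\in\cL$ labelled by a WQO and $x\notin\bar b$. Compare them by the embeddings of $\bar b$ in $\bar b'$ that send $x$ to $x'$. They form a WQO, because we can insert $x$ so as to stay in $\cL$ and give it a new incomparable label.

An injective tuple that is minimal outside $\cL$ has the form $\bar bx$ for such a pair, and does not embed in a longer minimal tuple. So the minimal tuples have bounded length. They form a finite set $\cF$ of orbits, and $\cL=\cL_\cF$. In the same way, marking $y$ and treating the case $y=\infty$ separately, the obstructions from which no entries can be removed have length at most some $N$. Thus (i) holds, and (ii) follows from the insertion property.
\end{proof}

\begin{theorem}\label{thm:algo}
A single algorithm computes local Gr\"obner bases for all effectively oligomorphic actions that have a good order system.
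\end{theorem}
\begin{proof}
Enumerate the certificates $(\cF,N)$, interleave the computations $\mathsf{saturate}(\cL_\cF,H)$, and return the first output. By Lemmas~\ref{lem:saturate} and~\ref{lem:certificate}, some computation terminates and every output is correct.
\end{proof}

\section{Cells}\label{sec:cells}

In this section and the next, the action is oligomorphic and monadically NIP. We look for subsets of $\X$ that can be permuted independently of their complement. For $C\subseteq\X$, let $\G[C]$ be the group of the elements of $\G$ that fix every point outside $C$. If $gC=C$, let $g_C$ be the permutation that equals $g$ on $C$ and the identity elsewhere.

\begin{definition}
A \emph{cell} is a definable set $C\subseteq\X$ such that $\G[C]$ has finitely many orbits on $C^n$ for every $n$.
\end{definition}

For instance, the open intervals of $(\Q,<)$ with rational endpoints are cells. After adding a dense and codense unary predicate, they remain cells, but the predicate is not one.

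Cells will come from indiscernible sequences. A \emph{line} is a non-constant indiscernible sequence $I=(d_t)$ of single elements of $\Omega$, indexed by $\R$ or by an open interval. We write $I_U$ for its restriction to $U$. A point $x$ \emph{cuts} $I$ if $I$ is not indiscernible over $x$. Together, (DP) and (IT) give:
\begin{equation}\label{eq:star}
\text{if no element of either of two lines cuts the other, then no point cuts both.}\tag{$\star$}
\end{equation}
Call $t$ a \emph{position} of $x$ in $I$ if $x$ cuts $I_U$ for every open interval $U\ni t$. The next lemma is known \cite{Blu11,BL24}; we include its short proof.

\begin{lemma}\label{lem:position}
A point has at most one position in a line $I=(d_t)$. If two increasing tuples $\bar s,\bar t$ of indices have the same order type over the positions of the entries of $\bar c$, then $d_{\bar s}\equiv_{\bar c}d_{\bar t}$. In particular, for an open interval $U$, a point cuts $I_U$ if and only if it has a position in $U$.
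\end{lemma}
\begin{proof}
Disjoint intervals of $I$ are mutually indiscernible, so uniqueness follows from (DP). One can pass from $\bar s$ to $\bar t$ by moving one index at a time, inside an open interval that avoids the other indices and the positions of $\bar c$. Each point of this interval has a neighbourhood on which $I$ is indiscernible over each entry of $\bar c$ and over each of the unmoved elements. By (IT) it is indiscernible over all of them together. So the type is locally constant along the move, and therefore constant.
\end{proof}

\begin{lemma}\label{lem:cells}
Let $C$ be $A$-definable.
\begin{enumerate}
\item[(a)] $C$ is a cell if and only if $g_C\in\G$ for all $g\in\G_A^\circ$. In that case $g_C\in\G_A^\circ$.
\item[(b)] The cells form a Boolean algebra that contains the finite sets.
\item[(c)] $C$ is a cell if and only if no point of $C$ cuts an $A$-indiscernible line disjoint from $C$.
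\end{enumerate}
\end{lemma}
\begin{proof}
(a) The condition is sufficient because $\G_A^\circ$ is oligomorphic. Conversely, let $C$ be a cell. Let $N_l$ be the subgroup of $\G[C]\cap\G_A$ that preserves each strong type of $l$-tuples over $A$. It is closed, normal in $\G_A$, and of finite index in $\G[C]\cap\G_A$. Hence it has finitely many orbits on each $C^n$, and they are the classes of an $A$-definable equivalence relation. Every $g\in\G_A^\circ$ preserves each of these orbits, so $g_C\in N_l$ by closedness. This holds for every $l$.

(b) Finite sets are clearly cells. Take $A$ over which two cells $C,D$ are definable, and apply (a) to $g_{\X\setminus C}=g_C^{-1}g$ and $g_{C\cap D}=(g_C)_D$.

(c) Let $C$ be a cell. By (a) and (b), tuples outside $C$ with the same strong type over $A$ have the same type over $C$. This is expressed by first-order sentences, so it holds in $\Omega$, and the condition on lines follows.

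Assume now that condition. For an $A$-definable set $D$, having the same type over $D$ is an $A$-definable equivalence relation on $n$-tuples, since it is an intersection of such relations. If it has infinitely many classes on an $A$-definable set, then Ramsey's theorem and compactness give an $A$-indiscernible sequence of inequivalent tuples of that set, indexed by $\R$.

By the hypothesis and (IT), the points outside $C$ therefore have finitely many types over $C$. So for each formula $\psi(\bar x,y)$, the points $y\notin C$ define finitely many relations on $C$. Their Boolean atoms are the classes of a finite $A$-definable equivalence relation. It follows that an $A$-indiscernible sequence of tuples of $C$, indexed by $\R$, is indiscernible over each $y\notin C$, and by (IT) over the complement of $C$. Hence the tuples of $C^n$ have finitely many types over that complement. Every $g\in\G_A^\circ$ preserves these types, so $g_C\in\G$.
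\end{proof}

The next two lemmas attach to each line a cell defined by a bounded number of parameters. As in Simon's work on linear orders in NIP structures \cite{Sim21}, the construction depends on whether the line is an indiscernible set. In both lemmas, $I=(d_t)_{t\in\R}$ is a line whose elements $d_{-7},d_{-6},\dots,d_7$ lie in $\X$.

\begin{lemma}\label{lem:ordered}
If $I$ is not an indiscernible set, there is a $15$-definable cell that contains $I_{(-1,1)}$ and all of whose points cut $I$.
\end{lemma}
\begin{proof}
Some transposition of adjacent entries changes the type of an increasing tuple of $I$. So there is a formula $\psi$ such that, whenever $s\ne t$ lie between the increasing tuples $\bar u<\bar v$,
\[
\psi(d_{\bar u},d_s,d_t,d_{\bar v})\iff s<t.
\]
Let $A=\{d_{-7},\dots,d_7\}$, let $J=(e_t)$ satisfy $J\equiv_AI$, and put $J'=J_{(-1,1)}$. Thus $e_z=d_z$ for the integers $|z|\le7$. All positions below are taken in $I$.

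\emph{Step 1: every element of $J'$ has a position in $[-1,1]$.} Let $-7\le z\le6$ be an integer, and let $\bar u<z<t<z+1<\bar v$. The formula $\psi(e_{\bar u},x,e_t,e_{\bar v})$ distinguishes $d_z$ from $d_{z+1}$. By Lemma~\ref{lem:position}, if no entry of $e_{\bar u}e_{\bar v}$ has a position in $[z,z+1]$, then $e_t$ has one.

A position belongs to at most two of the fourteen intervals $[z,z+1]$. By the pigeonhole principle we can choose $\bar u<-7$ and $\bar v>7$ so that the positions of $e_{\bar u}e_{\bar v}$ meet at most four of them. The observation then applies to one of the five intervals in $[-7,-2]$, and to one of the five in $[2,7]$. Choose new tuples $\bar u,\bar v$ in the interiors of these two intervals. The positions of the new $e_{\bar u}e_{\bar v}$ avoid $[-1,1]$, so the observation applies to $z=-1$ and $z=0$. Finally, $e_0=d_0$ has position $0$.

\emph{Step 2: a point that cuts $J'$ cuts $I$.} By Step 1 and (IT), $I_{(1,\infty)}$ is indiscernible over $J'$. It contains $d_2=e_2$, which does not cut $J'$, so none of its elements cuts $J'$. By \eqref{eq:star}, no point with a position greater than $1$ cuts $J'$. The same holds for positions less than $-1$.

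Suppose that $x$ cuts $J'$ but not $I$. Take an automorphism $g$ of $\Omega$ with $gx=x$ and $gd_t=d_{t+3}$ for all $t$. The elements of $gJ'$ have positions in $[2,4]$ and those of $g^{-1}J'$ in $[-4,-2]$, so none of them cuts $J'$. Thus no element of $J'$ or $gJ'$ cuts the other line. But $x$ cuts both, contradicting \eqref{eq:star}.

\emph{Step 3: the cell.} Let $C$ be the set of the points that cut $J'$ for some $J\equiv_AI$. It is invariant over $A$, hence $A$-definable. It contains $I_{(-1,1)}$, and its points cut $I$ by Step 2. Let $L$ be an $A$-indiscernible line disjoint from $C$, and let $J\equiv_AI$. No element of $L$ cuts $J'$, so $J'$ is indiscernible over $L$ by (IT). Every element of $J'$ then has the same type over $L$ as $d_0\in A$, and does not cut $L$. By \eqref{eq:star}, no point of $C$ cuts $L$. So $C$ is a cell by Lemma~\ref{lem:cells}(c).
\end{proof}

For indiscernible sets, the argument follows the triviality of forking in monadically stable theories \cite{BS85}. Related triviality results for monadically NIP theories are in \cite{Che26,Las26}.

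\begin{lemma}\label{lem:symmetric}
Let $I$ be an indiscernible set that is indiscernible over a finite set $A_1\subseteq\X$, and put $A=A_1\cup\{d_1,d_2,d_3\}$. There is an $A$-definable cell $O$, partitioned by an $A$-definable equivalence relation into cells called \emph{fibres}, such that:
\begin{enumerate}
\item[(a)] every point of $O$ cuts some $J\equiv_{A_1}I$, the elements of $I\setminus A$ lie in distinct fibres, and the fibre of $d_0$ is $4$-definable;
\item[(b)] for every $n$, the group $\G[O]\cap\G_A$ is transitive on the $n$-tuples of distinct fibres;
\item[(c)] a cell that meets infinitely many fibres contains infinitely many fibres.
\end{enumerate}
\end{lemma}
\begin{proof}
We use standard facts on indiscernible sets in NIP theories \cite[Section 2.2]{Sim15}. A formula with parameters has a constant truth value on the injective tuples of $I$ that avoid a suitable finite set. In one variable, this defines a global type $p_I$. Every infinite subset of $I$ defines the same type, and $p_I$ is invariant over that subset. Over any small set over which $p_I$ is invariant, its infinite Morley sequences are indiscernible sets and again define $p_I$. Put $p=p_I$.

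\emph{Step 1: triviality.} Let $p$ be invariant over a small set $Z$, and let $d\models p|Z$. Define
\[
F_Z(d)=\{x\in\Omega: d\not\models p|Zx\}.
\]
Then $d\models p|ZB$ for every small set $B$ disjoint from $F_Z(d)$. Indeed, let $J$ be an infinite Morley sequence of $p$ over $ZBd$. Then $\{d\}\cup J$ is an indiscernible set over each element of $Z\cup B$. Index it by an order without endpoints and apply (IT).

\emph{Step 2: $p$ is invariant over $d_1d_2d_3$.} Let $J$ be the image of $I$ under an automorphism that fixes these three points. We must show that $p_J=p_I$. By the pigeonhole principle, there is a countably infinite $J_0\subseteq J\setminus\{d_1,d_2,d_3\}$ whose positions in $I$ avoid two of $1,2,3$, say $1$ and $2$. Let $I_0$ be the infinite set of the $d_t$ such that $t$ is not a position of an element of $J_0$.

By Lemma~\ref{lem:position}, a small change of the indices of a pair from $I_0$ preserves its type over a given finite subset of $J_0$. So we may make the pair avoid any finite set, and all injective pairs from $I_0$ have the same type over $J_0$. One of them is $(d_1,d_2)$, which is a Morley sequence of $p_J$ over $J_0$. By Step 1 for $p_J$, all of $I_0$ is a Morley sequence of $p_J$ over $J_0$. Hence $p_I=p_{I_0}=p_J$.

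\emph{Step 3: the fibres.} It follows that $I\setminus A$ is a Morley sequence of $p$ over $A$. Let $d,d',d''$ range over the realisations of $p|A$, and write $F(d)=F_A(d)$. We have $d\in F(d)$. The relation $d'\in F(d)$ is symmetric, since it says that the two points do not form a Morley sequence.

If $d$ occurs at index $t$ in a Morley line over $A$, then every $x\in F(d)$ has position $t$ in that line, by Lemma~\ref{lem:position}. Positions are unique, so
\[
F(d)\cap F(d')\neq\emptyset\iff d'\in F(d).
\]
We claim that $F(d)=F(d')$ in this case. Suppose that $x\in F(d)\setminus F(d')$. Take $d''\models p|Axd'$, and an automorphism $g$ that fixes $Ax$ and maps $d'$ to $d''$. From $x\in F(d)\cap F(gd)$ we get $gd\in F(d)$, and from $d\in F(d')$ we get $gd\in F(d'')$. So $F(d)$ meets $F(d'')$, and $d\in F(d')\cap F(d'')$. This contradicts $d'\notin F(d'')$.

The sets $F(d)$ thus partition their union $O$, and we take them as the fibres. Let $L$ be an $A$-indiscernible line disjoint from $F(d)$. By Step 1, $d$ lies on a Morley line over $AL$, and this line is mutually indiscernible with $L$. Every point of $F(d)$ cuts it, and so does not cut $L$. By Lemma~\ref{lem:cells}(c), the fibres and $O$ are cells.

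\emph{Step 4: the three properties.} A Morley line over $A$ has the type of $I$ over $A_1$, and Step 1 gives $F(d_0)=F_{d_1d_2d_3}(d_0)$. This proves (a).

By Step 1, realisations of $p|A$ in $n$ distinct fibres form a Morley sequence. Two such sequences can be continued by a common infinite Morley sequence, so they have the same strong type over $A$. Now (b) follows from Lemma~\ref{lem:cells}(a).

For (c), let $B$ be a cell definable over a finite set $A'\supseteq A$. If $F(d)$ avoids $A'$, then $d$ lies on a Morley line over $A'$, which every point of $F(d)$ cuts. By Lemma~\ref{lem:cells}(c), applied to $B$ and to its complement, $F(d)$ is contained in $B$ or disjoint from it.
\end{proof}

\section{Existence of Good Order Systems}\label{sec:orders}

We now prove that the finite subsets of $\X$ are $\G$-orderable. The proof repeatedly contracts cells to single classes of an equivalence relation, so the induction needs a more general statement.

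\begin{definition}
A \emph{region} $(R,E)$ is a cell $R$ with a definable equivalence relation $E$ whose classes are cells. A subset of $R$ is \emph{large} if it meets infinitely many classes, and \emph{small} otherwise. Let $\cS_m(R,E)$ be the family of the finite subsets of $R$ with at most $m$ points in each class. The region is \emph{tame} if $\cS_m(R,E)$ is $\G[R]$-orderable for every $m$.
\end{definition}

If $R$ is small, the region is tame: the members of $\cS_m(R,E)$ have bounded size, and so fall into finitely many $\G[R]$-orbits. The \emph{rank} of a region is the number of $\G$-orbits of $30$-definable subsets of $\X$ that have a member which is a large subset of $R$. It is finite because $\G$ is oligomorphic.

Until Theorem~\ref{thm:tame}, fix a region $(R,E)$ and a finite set $A$ over which it is definable. We also write $E$ for its restrictions. If $C\subseteq R\setminus A$, then $\G[C]\le\G_A$ preserves $E$.

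Call a large cell $O\subseteq R\setminus A$ \emph{compressible} if $\G[O]$ can move every finite subset of $O$ into every large cell contained in $O$. This notion and the next two lemmas are modelled on arguments for Jordan groups \cite{AN96} and for micro-supported actions \cite{CRW17}.

\begin{lemma}\label{lem:overlap}
A compressible cell is a union of classes. The intersection of two compressible cells is empty or large.
\end{lemma}
\begin{proof}
Let $O$ be compressible. A class $Z$ with a point outside $O$ is preserved by $\G[O]$. Since every point of $O$ can be moved into the large cell $O\setminus Z$, the class $Z$ is disjoint from $O$.

Let $O'$ also be compressible, and suppose that $F=O\cap O'$ is a non-empty finite union of classes. Let $O$ be definable over $A'\supseteq A$, and let $Z$ be the union of $F$ and the classes that meet $A'$. By compressibility there are $h_1,h_2\in\G[O]$ such that $Z,h_1F,h_2F$ are pairwise disjoint, and $f\in\G[O']$ such that $f^{-1}F\cap Z=\emptyset$.

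The element $u_i=h_ifh_i^{-1}$ moves only points of $(O'\setminus F)\cup h_iF$. Both $u_1$ and $u_2$ agree with $f$ on $A'\cap(O'\setminus F)$ and fix the rest of $A'$. Hence $u_1O=u_2O$. Take $x\in F$. Then $f^{-1}x\notin O$ and $u_1f^{-1}x=h_1x$, so $h_1x\notin u_1O$. But $h_1x\in O$ is fixed by $u_2$, so $h_1x\in u_2O$, a contradiction.
\end{proof}

The \emph{components} of a family of sets are the unions of the connected components of its intersection graph.

\begin{lemma}\label{lem:components}
Let $\cD$ be a family of pairwise $\G$-conjugate large cells in $R\setminus A$. Assume that:
\begin{itemize}
\item $\cD$ is invariant under $\G_{A'}$ for some finite $A'\supseteq A$, and under $\G[U]$ for every $U\in\cD$;
\item every $U\in\cD$ is contained in some $U^+\in\cD$ such that $\G[U^+]$ can move every finite subset of $U$ into every large cell contained in $U$.
\end{itemize}
Then every component of $\cD$ is a compressible cell, and each of its finite subsets is contained in a member of $\cD$.
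\end{lemma}
\begin{proof}
First join two members only when their intersection is large. Let $\cK$ be a connected component of this graph, with union $K$. For $U\in\cK$, we have $U^+\in\cK$, and $\G[U]$ preserves $\cK$.

We claim that for $y\in K$ and $U\in\cK$, some $W\in\cK$ contains $y$ and has a large intersection with $U$. We use induction on the length $n$ of a path $V_0,\dots,V_n=U$ with $y\in V_0$. If $V_0^+\cap U$ is large, as happens when $n=0$, take $W=V_0^+$. Otherwise choose $g\in\G[V_0^+]$ with $gy\in V_0\cap V_1$. By induction, some $W'\in\cK$ contains $gy$ and has a large intersection with $U$. Then $g^{-1}W'$ contains $y$ and the large set $(W'\cap U)\setminus V_0^+$.

Next we show by induction that every finite subset of $K$ lies in a member of $\cK$. Let $S\subseteq U\in\cK$ be finite, and let $y\in K$. If $y\in U^+$, then $U^+$ contains $S\cup\{y\}$. Otherwise take $W$ from the claim, and $g\in\G[U^+]$ with $gS\subseteq U\cap W$. Since $gy=y$, the member $g^{-1}W$ contains $S\cup\{y\}$.

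Consequently, a definable set $B$ that has a large intersection with $K$ has a large intersection with a member of $\cK$. Indeed, the number of classes met by $B\cap U$ has no finite bound for $U\in\cK$. It also takes only finitely many values, because the conjugates of $U$ form finitely many orbits under the stabiliser of the parameters of $B$ and $E$.

The set $K$ is definable over $A'$ and the parameters of any $U\in\cK$. By following a path, $\G[K]$ can move every finite subset of $K$ into every large cell contained in any member of $\cK$. Since $\G[U]\le\G[K]$, it follows that $K$ is a cell. By the previous paragraph, it is compressible.

If the unions of two connected components had a large intersection, two applications of that paragraph would give an edge between them. So they are disjoint by Lemma~\ref{lem:overlap}, and these unions are the components of $\cD$.
\end{proof}

\begin{lemma}\label{lem:compressible}
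If $R$ is large, there is a compressible cell $O$ such that $O$ is $30$-definable or $(O,E)$ is tame.
\end{lemma}
\begin{proof}
Call a $15$-definable cell \emph{basic}. Note that $R\setminus A$ is a large cell.

\emph{Case 1: every large cell in $R\setminus A$ contains a large basic cell.} We first show that every large cell $C\subseteq R\setminus A$ contains a large basic cell $D$ that $\G[C]$ can move into every large cell contained in $D$. By Lemma~\ref{lem:cells}(a), $\G[C]$ has finitely many orbits on the basic cells contained in $C$. Choose a large cell $B\subseteq C$ that contains members of as few of these orbits as possible. Any large basic cell $D\subseteq B$ then has the property.

Now take $C$ large and basic, and take such a $D$. Apply the same statement to $D$ to obtain $D_1\subseteq D$. The family $\cD=\{gD:g\in\G[C]\}$ has a member $U\subseteq D_1$. The second hypothesis of Lemma~\ref{lem:components} holds for this member with $U^+=D$, and hence for all members by conjugation. The first hypothesis is clear. So the component $O$ that contains $D$ is compressible. It is preserved by every element of $\G$ that preserves $C$ and $D$, and is therefore $30$-definable.

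\emph{Case 2: some large cell $B\subseteq R\setminus A$ contains no large basic cell.} Let $B$ be definable over $A_1\supseteq A$. Take an $A_1$-indiscernible line $I$ of pairwise $E$-inequivalent points of $B$. After applying an automorphism over $A_1$, its elements $d_{-7},\dots,d_7$ lie in $\X$. By Lemma~\ref{lem:cells}(c) for the complement of $B$, every point that cuts some $J\equiv_{A_1}I$ is in $B$. By Lemma~\ref{lem:ordered}, $I$ must therefore be an indiscernible set.

Lemma~\ref{lem:symmetric} gives a large cell $O\subseteq B$. Let $\cH$ be the group in its part (b). The fibres are basic, hence small, and they all meet the same number $l$ of classes. A large cell in $O$ thus meets infinitely many fibres, and parts (b) and (c) show that $O$ is compressible.

Fix $m$. In one fibre $F$, choose an injective tuple $\bar p$ into which $\G[F]$ can move every subset of $F$ of size at most $lm$. The group $\cH$ is oligomorphic on $O$. By Ramsey's theorem and compactness, there are $\cH$-images $\bar p_0,\bar p_1,\dots$ of $\bar p$, in distinct fibres, such that any two finite subsequences of equal length are $\cH$-conjugate.

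Every $S\in\cS_m(O,E)$ can be moved into some $\bar p_0\cdots\bar p_n$ by $\G[O]$: first move its fibres, and then move its points inside each fibre. Enumerate $S$ in the resulting order. A $Y$-labelled set becomes a word over $(Y\sqcup\{\bot\})^{|\bar p|}$, where $\bot$ marks the absent points. Embeddings of words give $\G[O]$-embeddings, so $(O,E)$ is tame by Higman's lemma.
\end{proof}

The next lemma uses the minimal bad sequence argument of Nash-Williams \cite{NW63}.

\begin{lemma}\label{lem:kruskal}
Let $O$ be compressible and $30$-definable. If all regions of smaller rank than $(R,E)$ are tame, then $(O,E)$ is tame.
\end{lemma}
\begin{proof}
Let $O'\subseteq O$ be a large $\G$-conjugate of $O$. Inclusion maps the $\G[O']$-orbits of $n$-tuples of $O'$ to the $\G[O]$-orbits of $n$-tuples of $O$. This map is onto by compressibility. The two sets of orbits have the same finite size, so it is a bijection. In other words,
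\begin{equation}\label{eq:generic}
\text{tuples of $O'$ that are $\G[O]$-conjugate are $\G[O']$-conjugate.}
\end{equation}
In particular, $O'$ is compressible.

For $a\in O$, let $Z_a$ be the class of $a$, and put $R_a=O\setminus Z_a$. Let $\cD_a$ be the possibly empty family of the large $\G$-conjugates of $O$ contained in $R_a$. Lemma~\ref{lem:components} applies to it with $U^+=U$. Obtain $E_a$ from $E$ by merging each component of $\cD_a$ into one class. Then $(R_a,E_a)$ is a region. Its large sets are large in $(R,E)$, and none of them is conjugate to $O$. So it has smaller rank, and is tame.

Fix $m$, and a finite set $A_0\subseteq O$ that meets every $\G[O]$-orbit of points. We enumerate the sets $S\in\cS_m(O,E)$ by induction on their size. For $S\neq\emptyset$, choose a $\G[O]$-image $S^*$ that contains some $a\in A_0$. It suffices to enumerate $S^*$. We distinguish:
\begin{itemize}
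\item the \emph{root} $S^*\cap Z_a$;
\item the \emph{children}, which are the non-empty sets $S^*\cap K$ for the components $K$ of $\cD_a$;
\item the \emph{skeleton}, which is obtained from $S^*\cap R_a$ by keeping one point of each child.
\end{itemize}
The root and the skeleton have enumerations given by the tameness of $(Z_a,E)$ and of $(R_a,E_a)$. The children are smaller than $S$, so they are already enumerated. List the root and then the skeleton, with each kept point replaced by the enumeration of its child.

Suppose that for some WQO $Y$ there is a bad sequence $S_0,S_1,\dots$ of labelled enumerated sets. Choose each $S_i$ of least possible size, given the previous ones. The labelled children of the $S_i$ form a WQO $Y'$ under $\G[O]$-embedding. Otherwise there would be a bad sequence $T_0,T_1,\dots$ of children, and we may assume that the parent $S_n$ of $T_0$ has the least index among their parents. A child embeds in its parent, so $S_0,\dots,S_{n-1},T_0,T_1,\dots$ would be bad, against the choice of $S_n$.

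Label the skeletons by $Y\sqcup Y'$, each kept point being labelled by its child. There are $i<j$ with the same point $a$, and an element $g\in\G[Z_a]\,\G[R_a]$ that embeds the root and the skeleton of $S_i$ in those of $S_j$. This element permutes the components of $\cD_a$.

Let $T\subseteq K$ be a child of $S_i$. Some $h\in\G[O]$ embeds $T$ in the child of $S_j$ that lies in $gK$. The tuples $gT$ and $hT$ are $\G[O]$-conjugate, and by Lemma~\ref{lem:components} they lie in a common member of $\cD_a$ inside $gK$. By \eqref{eq:generic}, an element of $\G[gK]$ maps $gT$ to $hT$. These corrections, one for each child, have disjoint supports. Composing $g$ with them embeds $S_i^*$ in $S_j^*$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:contract}
Let $O$ be compressible, with $(O,E)$ tame. Obtain $E'$ from $E$ by merging each component of $\{gO:g\in\G_A\}$ into one class. Then $(R,E')$ is an $A$-definable region. If it is tame, so is $(R,E)$.
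\end{lemma}
\begin{proof}
The first claim follows from Lemmas~\ref{lem:overlap} and~\ref{lem:components}. Let $K_0$ be the component that contains $O$. The region $(K_0,E)$ is tame, because $\G[K_0]$ moves each of its finite subsets into $O$. Fix $m$. We first find a finite non-empty set $P\subseteq K_0$ such that
\begin{equation}\label{eq:frame}
\text{on each $T\in\cS_m(K_0,E)$, every $u\in\G_{A\cup P}$ agrees with an element of $\G[K_0]$.}
\end{equation}

We claim that there is an $n$ such that two tuples with underlying sets in $\cS_m(K_0,E)$ are $\G[K_0]$-conjugate whenever their corresponding subtuples of length at most $n$ are. Otherwise, minimal counterexamples give arbitrarily long injective tuples $\bar cx$ and $\bar cy$ that are not conjugate, while $\bar c'x$ and $\bar c'y$ are conjugate for every proper subtuple $\bar c'$ of $\bar c$. The sets $\bar c\cup\{x,y\}$ belong to $\cS_{m+1}(K_0,E)$. Give $x$, $y$ and the entries of $\bar c$ three incomparable labels. No such set embeds in a larger one, which contradicts tameness.

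Let $P$ contain a tuple from each $\G[K_0]$-orbit of $K_0^n$. An element $u\in\G_{A\cup P}$ preserves $K_0$ and normalises $\G[K_0]$. So it preserves each of these orbits, and the claim gives \eqref{eq:frame}.

For each component $K$, choose $\theta_K\in\G_A$ with $\theta_KK_0=K$. Fix $p_0\in P$. Given $S\in\cS_m(R,E)$, put $T_K=\theta_K^{-1}(S\cap K)\in\cS_m(K_0,E)$. Form $\widehat S$ from $S$ by replacing each non-empty $S\cap K$ by $\theta_KP$, and adding $A\cap R$. Then $\widehat S\in\cS_{m'}(R,E')$ for $m'=m+|A|+|P|$. To enumerate $S$, take the enumeration of $\widehat S$, substitute the enumerated set $\theta_KT_K$ for $\theta_Kp_0$, and delete the other auxiliary points.

Let $S$ be labelled by $Y$. Label $\theta_Kp\in\widehat S$ by $p$ and the labelled enumerated set $T_K$. Label each point of $A\cap R$ by its own name and by its label in $S$, or $\bot$ if it is absent. Keep the other labels. All these labels range over a WQO, in which distinct names are incomparable.

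In any infinite sequence, there are therefore $S$ and a later $S'$ such that some $g\in\G[R]$ embeds $\widehat S$ in $\widehat{S'}$. The element $g$ fixes $A$, so it permutes the components. Let $K$ meet $S$, and put $K'=gK$. The labels show that $u=\theta_{K'}^{-1}g\theta_K$ fixes $P$, and that some $h\in\G[K_0]$ embeds $T_K$ in $T'_{K'}$. By \eqref{eq:frame}, $u$ agrees on $T_K$ with some $v\in\G[K_0]$. Composing $g$ with the elements $\theta_{K'}hv^{-1}\theta_{K'}^{-1}\in\G[K']$, one for each $K$, embeds $S$ in $S'$.
\end{proof}

\begin{theorem}\label{thm:tame}
Every oligomorphic monadically NIP action has a good order system.
\end{theorem}
\begin{proof}
We show that every region is tame. Otherwise, take a region $(R,E)$ of least rank that is not tame, and a finite set $A$ over which it is definable. Coarsening $E$ does not increase the rank, and there are finitely many $A$-definable equivalence relations. So we may assume that every $A$-definable region $(R,E')$ with $E'$ strictly coarser than $E$ is tame.

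The cell $R$ is large. Lemmas~\ref{lem:compressible} and~\ref{lem:kruskal} give a compressible cell $O$ with $(O,E)$ tame. The relation $E'$ of Lemma~\ref{lem:contract} is strictly coarser than $E$, since $O$ is large. So $(R,E)$ is tame, a contradiction.

In particular, the region $(\X,=)$ is tame, and Lemma~\ref{lem:system} applies.
\end{proof}

\section{Undecidability Results}\label{sec:undec}

In this section the action is effectively oligomorphic and not monadically NIP. As in \cite{GLo25}, we simulate a machine along a path by monomial rewriting. There are three difficulties. Theorem~\ref{thm:BL} provides tuples, whereas a monomial does not record how its indeterminates are grouped. A rule can only test lower bounds on exponents. Finally, a rule that introduces new indeterminates does not control how they are related to most of the old ones. The following notion deals with the first two.

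\begin{definition}
A \emph{track} consists of an injective tuple $\bar e$ of length at least $2$, injective tuples $\bar x_n$ $(n\in\Z)$ of a common length $\ell$, and a weight function $w\colon V\to\{1,\dots,k\}$ on $V=\bigcup_n\bar x_n$, such that:
\begin{enumerate}
\item[(T1)] $\bar x_n$ begins with $z_n,z_{n+1},z_{n-1}$, where the $z_n$ are distinct. The tuple $w(\bar x_n)$ does not depend on $n$. For each $v\in V$, the set $\{n:v\in\bar x_n\}$ is an interval.
\item[(T2)] For some $d$, the orbit of $\bar e\,\bar x_{n_1}\cdots\bar x_{n_\ell}$ depends only on the differences $n_i-n_j$, truncated to $[-d,d]$.
\item[(T3)] If $\bar y\in V^\ell$ begins with $z_n$, satisfies $\bar y\equiv_{\bar e}\bar x_n$, and has $w(\bar y)\ge w(\bar x_n)$ entrywise, then $\bar y=\bar x_n$.
\end{enumerate}
\end{definition}

\paragraph{Finding a track.} Take $\varphi$, $\bar a_i$, $\bar b_j$ and $c_{ij}$ from Theorem~\ref{thm:BL}. We call $i$ a \emph{row index} and $j$ a \emph{column index}. The \emph{sites} are the entries of the $\bar a_i$ (\emph{row sites}), the entries of the $\bar b_j$ (\emph{column sites}), and the $c_{ij}$.

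By the product Ramsey theorem and compactness, we may let both indices range over three consecutive copies of $\Q$, and assume that the array is indiscernible over the parameters of $\varphi$. This means that the type of a tuple of sites is unchanged when an increasing map is applied to its row indices, or to its column indices. The array is countable, so we may also assume that it lies in $\X$. We treat constant entries of $\bar a_i$ and $\bar b_j$ as parameters and remove repeated entries. By indiscernibility, distinct sites are then distinct points.

A site is \emph{inner} if all its indices are in the middle copy of $\Q$. Let $Q$ consist of the parameters and the sites with no index in the middle copy. Let $\sigma^t$ add $t$ to all the indices of an inner site. We will use the following consequence of indiscernibility.
\begin{enumerate}
\item[($\dagger$)] Let $\bar s\equiv_Q\bar s'$ be tuples of inner sites, with row indices in an interval $U$ and column indices in an interval $U'$. Then they have the same type over the union of $Q$ and all the inner sites with no row index in $U$ and no column index in $U'$.
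\end{enumerate}
Indeed, finitely many such sites can be pushed into $Q$ by increasing maps that fix $U$ and $U'$.

A partition $(W_1,W_2)$ of a finite set $W$ of inner sites is \emph{free} if $W_1W_2\equiv_QW_1\,\sigma^tW_2$ for all large $t$. Here and below, finite sets carry fixed enumerations. We call $W$ \emph{connected} if each of its free partitions has an empty part. A free partition restricts to a free partition of every subset, so it never splits a connected subset.

\begin{lemma}\label{lem:connected}
Some connected set contains $c_{00}$ and $c_{11}$.
\end{lemma}
\begin{proof}
Partition $\bar a_0\bar b_0c_{00}$ into non-empty sets $T_1,\dots,T_n$ with
\[
T_1\cdots T_n\equiv_Q\sigma^1T_1\cdots\sigma^nT_n
\]
and $n$ as large as possible. Each $T_l$ is connected, since by ($\dagger$) a non-trivial free partition of $T_l$ would allow a larger $n$. Let $C=T_r$ be the part that contains $c_{00}$. Each other part consists only of row sites or only of column sites, because separating the two kinds is a free partition. Write $C_{ij}$ for the copy of $C$ with row index $i$ and column index $j$, and $P_i$ for the copy with index $i$ of a part $P$ of row sites. These copies are connected.

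We claim that $C$ contains a row site, or else some part $P$ of row sites satisfies
\begin{equation}\label{eq:link}
C_{00}P_{-1}\not\equiv_QC_{00}P_1.
\end{equation}
Suppose that neither holds. Let $\bar a'\bar b'c_{rr}$ be the tuple obtained from $\bar a_0\bar b_0c_{00}$ by applying $\sigma^l$ to each $T_l$. Changing the row index of $C_{rr}$ changes only its site $c_{rr}$. By the failure of \eqref{eq:link} and by ($\dagger$), we can move this index past the parts of row sites, one at a time, without changing the type. Hence
\[
\bar a_0\bar b_0c_{00}\equiv_Q\bar a'\bar b'c_{rr}\equiv_Q\bar a'\bar b'c_{n+1,r}.
\]
We also have $\bar a'\equiv_Q\bar a_0$ and $\bar b'c_{n+1,r}\equiv_Q\bar b_0c_{00}\equiv_Q\bar b_0c_{n+1,0}$. Two more applications of ($\dagger$) give $\bar a_0\bar b_0c_{00}\equiv_Q\bar a_0\bar b_0c_{n+1,0}$. But $\varphi$ distinguishes these tuples. This proves the claim.

Put $\alpha=0$ if $C$ contains a row site, and $\alpha=1$ otherwise. Consider a set $W$ that contains $C_{ij}$ and $C_{i+\alpha,j'}$, and also $P_{i+1/2}$ if $\alpha=1$. Every free partition of $W$ satisfies
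\[
C_{ij}\subseteq W_2\implies C_{i+\alpha,j'}\subseteq W_2.
\]
For $\alpha=0$, the two connected sets share a site. For $\alpha=1$, \eqref{eq:link} shows that $C_{ij}\subseteq W_2$ forces $P_{i+1/2}\subseteq W_2$, and that this in turn forces $C_{i+1,j'}\subseteq W_2$. The same argument for columns gives $\beta\in\{0,1\}$ and an implication from $C_{ij}$ to $C_{i',j+\beta}$.

Let $W$ be the union of the sets involved in the cycle of implications
\[
C_{00}\xrightarrow{\text{ row }}C_{\alpha,1-\beta}\xrightarrow{\text{ column }}C_{11}\xrightarrow{\text{ row }}C_{1+\alpha,-\beta}\xrightarrow{\text{ column }}C_{00}.
\]
The auxiliary sets also lie on this cycle. So in a free partition, $W_2$ is empty or equal to $W$.
\end{proof}

\begin{lemma}\label{lem:track}
There is a track.
\end{lemma}
\begin{proof}
Take $W$ from Lemma~\ref{lem:connected}, and put $V=\bigcup_{j\in\Z}\sigma^jW$. Call a tuple $\bar y$ from $V$ a \emph{copy} if $\bar y\equiv_QW$.

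A copy cannot be split into non-empty parts $\bar y_1,\bar y_2$ with all the indices of $\bar y_1$ below all those of $\bar y_2$. Otherwise, for the corresponding partition of $W$ and for large $t$, indiscernibility and ($\dagger$) would give
\[
W_1W_2\equiv_Q\bar y_1\bar y_2\equiv_Q\bar y_1\,\sigma^t\bar y_2\equiv_QW_1\,\sigma^t\bar y_2\equiv_QW_1\,\sigma^tW_2,
\]
although $W$ is connected. The two indices of a site of $V$ differ by a bounded amount. Hence the indices of a copy lie in an interval of bounded length, and such an interval contains the indices of only finitely many sites of $V$.

The union $B_j$ of the copies that contain $c_{jj}$ is therefore finite. We have $B_j=\sigma^jB_0$, and $B_j$ contains $c_{j-1,j-1}$ and $c_{j+1,j+1}$. Choose $M\ge1$ with $B_j\cap B_{j'}=\emptyset$ whenever $|j-j'|\ge M$. Let $w$ number the finitely many orbits of $\sigma^M$ on $V$. Then $w$ is injective on each $B_j$. Tuples of $|W|$ inner sites have finitely many types over $Q$. So we can choose an injective tuple $\bar e$ from $Q$, of length at least $2$, over which these types remain distinct.

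Let $f\colon B_j\to V$ preserve types over $\bar e$, fix $c_{jj}$, and decrease no weight. It maps copies through $c_{jj}$ to copies through $c_{jj}$, so it permutes $B_j$. A permutation of a finite set that decreases no weight preserves all weights. Hence $f$ is the identity.

Put $z_n=c_{nM,nM}$. Let $\bar x_0$ enumerate $B_{-M}\cup\dots\cup B_M$, starting with $z_0,z_1,z_{-1}$, and put $\bar x_n=\sigma^{nM}\bar x_0$. Property (T3) follows by applying the previous paragraph to $B_{nM}$, then to $B_{nM\pm1}$, and so on. Property (T2) follows from indiscernibility. For (T1), the set $\{j:v\in B_j\}$ has diameter less than $M$, so its $M$-neighbourhood is an interval, and $v\in\bar x_n$ exactly when $nM$ is in that interval.
\end{proof}

\paragraph{Encoding tapes.} Fix a track. A \emph{tape} is a sequence $t=(\bar f,\bar y_0,\dots,\bar y_n)$ of tuples such that, for all $n_1,\dots,n_\ell\in\{0,\dots,n\}$, the tuples $\bar f\,\bar y_{n_1}\cdots\bar y_{n_\ell}$ and $\bar e\,\bar x_{n_1}\cdots\bar x_{n_\ell}$ are in the same orbit. We call the $\bar y_i$ its \emph{windows}, and write $u_i$ for the first entry of $\bar y_i$. The basic example is $t_n=(\bar e,\bar x_0,\dots,\bar x_n)$.

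The entries of the windows of $t$ correspond bijectively to those of $t_n$, and inherit their weights. Any $\ell$ entries lie in at most $\ell$ windows, so (T1) and (T3) hold within every tape, with $\bar f$ in place of $\bar e$.

Let $[t]$ be the product of the $y^{w(y)}$ over the distinct entries $y$ of the windows. For a tuple $\bar r$ of \emph{registers}, possibly with repetitions, put
\[
\reg(\bar r)=\prod_i r_i^{(k+1)2^i}.
\]
For $\bar r,\bar r'$ of equal length and any monomial $\mm$, we have
\begin{equation}\label{eq:registers}
\reg(\bar r')\,\mm\ \text{ divides }\ \reg(\bar r)\,[t]\quad\Longrightarrow\quad\bar r'=\bar r\ \text{ and }\ \mm\text{ divides }[t].
\end{equation}
To see this, divide the exponents by $k+1$ and round down. This gives $\sum_{r'_i=x}2^i\le\sum_{r_i=x}2^i$ for every $x$. The totals over all $x$ agree, so equality holds throughout, and binary expansions are unique.

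\begin{lemma}\label{lem:antichain}
$(\Mon(\X),\gdiv)$ is not a WQO.
\end{lemma}
\begin{proof}
Suppose that $g\in\G$ maps $\reg(\bar e,z_0,z_n)[t_n]$ to a divisor of $\reg(\bar e,z_0,z_{n'})[t_{n'}]$. By \eqref{eq:registers}, $g$ fixes $\bar e$ and $z_0$, and $gz_n=z_{n'}$. By (T3) it fixes $\bar x_0$, hence $z_1$, hence $\bar x_1$, and so on. So $gz_n=z_n$ and $n=n'$. These monomials form an infinite antichain.
\end{proof}

\paragraph{Simulating a machine.} Let $\mathcal M$ be a deterministic two-counter machine, started with empty counters. Whether it halts is undecidable \cite{Min67}. We deal with the third difficulty by holding a proposed new window in registers until it has been checked against the whole tape.

A \emph{configuration} consists of a tape $t=(\bar f,\bar y_0,\dots,\bar y_n)$, a \emph{candidate} $\bar y\in\X^\ell$, a control state, and $h=\ell+1$ heads at positions $n_1,\dots,n_h\in\{0,\dots,n\}$. Its \emph{view} is the orbit of $(\bar f,u_0,u_n,\bar y,\bar y_{n_1},\dots,\bar y_{n_h})$. There are finitely many views. The view shows which heads coincide and which are at an end of the tape.

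A deterministic automaton performs \emph{steps}. Depending on the state and the view, a step changes the state and moves each head by at most one position, without leaving the tape. We choose an automaton with distinguished states $\mathsf{idle}$, $\mathsf{check}$, $\mathsf{accept}$, $\mathsf{run}$ and $\mathsf{halt}$ that behaves as follows.
\begin{itemize}
\item It has no steps from $\mathsf{idle}$, $\mathsf{accept}$ or $\mathsf{halt}$.
\item Started in $\mathsf{check}$ with all heads at $0$, it never enters $\mathsf{halt}$. It enters $\mathsf{accept}$ if and only if $t\bar y$ is a tape, and then all heads are back at $0$.
\item Started in $\mathsf{run}$ with all heads at $0$, it never enters $\mathsf{accept}$. It enters $\mathsf{halt}$ if and only if $\mathcal M$ halts without a counter exceeding $n$.
\end{itemize}
For the check, $\ell$ heads run through all tuples of indices in $\{0,\dots,n+1\}$. The index $n+1$ stands for the candidate, and is represented by a head at $n$ and a flag in the state. The extra head measures the truncated differences, which determine the required orbit by (T2). For the run, two heads serve as the counters.

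We also allow the following \emph{jumps}, when all heads are at $0$. In state $\mathsf{idle}$ one may replace the candidate by any other, or pass to $\mathsf{check}$, or pass to $\mathsf{run}$. In state $\mathsf{accept}$, if $t\bar y$ is a tape, one may \emph{extend} the tape to $t\bar y$ and pass to $\mathsf{idle}$. A \emph{move} is a step or a jump.

The \emph{code} of a configuration is $\reg(\bar r)[t]$, where
\[
\bar r=(\bar f,u_0,u_n,\bar y,u_{n_1},\dots,u_{n_h},\bar s)
\]
and $\bar s$ spells the state as a word of fixed length over the first two entries of $\bar f$.

For a move from $\reg(\bar r)[t]$ to $\reg(\bar r')[t']$, let $Z$ be the union of the windows under the heads before and after the move. For an extension, add to $Z$ the last two windows of $t'$. The \emph{rule} of the move is
\[
\reg(\bar r)\,[t]_Z\leftrightarrow\reg(\bar r')\,[t']_Z,
\]
where the subscript keeps only the indeterminates in $Z$. These rules form an equivariant set and have bounded degree, so they form finitely many orbits. Finally, we add the \emph{erasing rules} $\reg(\bar r)\,x\leftrightarrow\reg(\bar r)$ and $\reg(\bar r)\leftrightarrow\reg(\bar r')$, for all $x\in\X$ and all $\bar r,\bar r'$ whose equality patterns spell $\mathsf{halt}$.

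Call a configuration \emph{safe} if the sequence of steps that starts from it, including the configuration itself, never visits $\mathsf{halt}$, and visits $\mathsf{accept}$ only if $t\bar y$ is a tape.

\begin{lemma}\label{lem:faithful}
Applying a rule, in either direction, to the code of a safe configuration $\gamma$ gives the code of a configuration $\gamma'$ such that $\gamma\to\gamma'$ or $\gamma'\to\gamma$ is a move.
\end{lemma}
\begin{proof}
By \eqref{eq:registers}, the matched side of the rule has the same registers as $\gamma$, and its remaining factor divides the monomial of the tape of $\gamma$. So the rule is not an erasing rule, and comes from a move, possibly on another tape. That move and $\gamma$ agree on $\bar f$, on the state, on the candidate, and on the first entries of the end windows and of the windows under the heads. By (T3), the windows under the heads agree as well.

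Suppose that the move is a step, and consider a head that it displaces. The end registers agree, so the neighbouring position in that direction also exists on the tape of $\gamma$. The first entry of the neighbouring window can be read in the current window, so the neighbouring windows agree by (T3). Let $\gamma'$ result from $\gamma$ by the same change of state and the same displacements. The views of $\gamma$ and $\gamma'$ are those of the two ends of the move. So they are linked by a step, and the rule produces the code of $\gamma'$.

For jumps other than extensions there is nothing more to check. If an extension rule is applied forwards, the last windows agree by (T3), and $t\bar y$ is a tape because $\gamma$ is safe. The rule adds the entries of $\bar y$ that are not in the last window. By (T1), these are exactly the entries that are new to the tape, so the new tape is correctly encoded.

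If an extension rule is applied backwards, the two end registers differ, so the tape of $\gamma$ has at least two windows. By (T3), its last two windows are those of the rule, and the last one is the candidate. By (T1), the rule removes exactly the entries that occur only in the last window. The result encodes a configuration from which an extension leads to $\gamma$.
\end{proof}

\begin{theorem}\label{thm:reach}
If an effectively oligomorphic action is not monadically NIP, its monomial reachability problem is undecidable.
\end{theorem}
\begin{proof}
The source is the code of an $\mathsf{idle}$ configuration on $t_0$. The target is $\reg(\bar r)$ for some $\bar r$ that spells $\mathsf{halt}$.

This instance is computable from $\mathcal M$. The orbit of the rule of a move is determined by its kind, its two states, and the orbit of the tuple formed by $\bar f$, the end registers, the candidates and the windows involved. Which of these orbits occur on tapes, for each kind of move and each displacement of the heads, is finite information that does not depend on $\mathcal M$. We build it into the reduction.

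Suppose that $\mathcal M$ halts with counters at most $n$. Propose, check and append $\bar x_1,\dots,\bar x_n$ in turn. Then run $\mathcal M$, and use the erasing rules to reach the target.

Suppose that $\mathcal M$ does not halt. Then both ends of every jump are safe. One end of a step is safe if and only if the other is, because steps are deterministic and none leaves $\mathsf{accept}$ or $\mathsf{halt}$. The source is the code of a safe configuration. By Lemma~\ref{lem:faithful}, so is every monomial reachable from it. Hence the target is not reachable.
\end{proof}

\section{The Dichotomy and Its Applications}\label{sec:dichotomy}

\begin{proof}[Proof of Theorems~\ref{thm:compute}, \ref{thm:undec} and~\ref{thm:dichotomy}]
We use the numbering of Theorem~\ref{thm:dichotomy}. If (7) holds, Theorem~\ref{thm:tame} gives a good order system. Then (4) and (6) hold by Lemma~\ref{lem:hilbert}, and (1) holds by Theorem~\ref{thm:algo}.

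The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) were noted in Section~\ref{sec:prelim}, and (6)$\Rightarrow$(5) is trivial. For (4)$\Rightarrow$(5), the prefixes of a bad sequence of monomials generate a strictly increasing chain of equivariant ideals, whose union has no orbit-finite generating set. Finally, (5)$\Rightarrow$(7) by Lemma~\ref{lem:antichain}, and (3)$\Rightarrow$(7) by Theorem~\ref{thm:reach}. This proves Theorem~\ref{thm:dichotomy}.

Theorem~\ref{thm:undec} follows from (3)$\Rightarrow$(4). Under (4) there is a good order system, so the single algorithm of Theorem~\ref{thm:algo} proves the first part of Theorem~\ref{thm:compute}. If the action also preserves a computable total order, then by (6) the increasing tuples form a good order system $\cL$. By Lemma~\ref{lem:saturate}, $\mathsf{saturate}(\cL,H)$ returns an equivariant Gr\"obner basis for that order.
\end{proof}

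The following applications were obtained in \cite{GLo25} under the hypotheses of Theorem~\ref{thm:source} or for reducts. A reversible Petri net with data in $\X$ and $n$ places is a monomial rewrite system over $\X\times\{1,\dots,n\}$.

\begin{corollary}
Let the action be effectively oligomorphic. Reachability in reversible Petri nets with data in $\X$ is decidable if and only if the equivariant Hilbert basis property holds. In that case, inclusion and equality of equivariant ideals are decidable, and their intersections are computable.
\end{corollary}
\begin{proof}
Without the property, reachability is undecidable for one place. With the property, the monomials over $\X\times\{1,\dots,n\}$ form a WQO, by condition (6) for $Y=\N^n$. So Theorem~\ref{thm:compute} applies to these actions, uniformly in $n$.

Inclusion is tested on representatives of the generators. For intersections, add an indeterminate $s$ fixed by $\G$. The monomials still form a WQO. The ideal $\cI\cap\cJ$ is the intersection of $\K[\X]$ with the ideal generated by $s\cI$ and $(1-s)\cJ$. It is generated by the polynomials without $s$ in a local Gr\"obner basis of the latter.
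\end{proof}

\section{Concluding Remarks}

For effectively oligomorphic actions, finite generation, the computability of Gr\"obner bases and the decidability of membership coincide, and do not depend on the computable field. Two questions lie outside these results.

\paragraph{Complexity.} Our termination proof rests on minimal bad sequences and gives no bound on the running time. For a fixed action, a certificate of a good order system can be fixed once and for all. The question is then how the length of the bad sequences in Lemma~\ref{lem:saturate} depends on the action.

\paragraph{Beyond oligomorphic groups.} The dichotomy needs oligomorphicity. For the trivial group, membership is decidable although the basis property fails \cite{GLo25}. We have not treated the monoids of embeddings of arbitrary structures studied in \cite{GLa24}. Our construction of orders relies on inverses and on the finiteness of the number of orbits, so it does not apply to them as it stands.

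\end{document}
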